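\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{pg}[subsection]{}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{example}[subsection]{Example}
\numberwithin{equation}{subsection}
\newcommand{\R}{\mathrm R}
\newcommand{\rH}{\mathrm H}
\newcommand{\rL}{\mathrm L}
\newcommand{\F}{\mathrm F}
\newcommand{\rp}{\mathrm{rp}}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bB}{\mathbf B}
\newcommand{\bP}{\mathbf P}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bF}{\mathbf F}
\newcommand{\bD}{\mathbf D}
\newcommand{\ms}{\mathscr}
\newcommand{\fg}{\mathfrak g}
\newcommand{\oX}{\overline X}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\fib}{fib}
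\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\cHom}{\mathscr H\!\mathit{om}}

\begin{document}
\title{Duality and Euler characteristics in flat cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a duality theorem for the cohomology of a commutative finite locally free group scheme on a variety of characteristic $p$, with no restriction on the dimension or the singularities. Over a finite field we extend it to compact supports, and deduce that compactly supported flat cohomology does not depend on the compactification. We also prove an Euler--Poincar\'e formula on proper schemes over $\bF_q$, $\bZ_p$ and $\bZ$, which expresses the Euler characteristic of the group scheme through that of its Lie complex.
\end{abstract}
\maketitle

\section{Introduction}

\begin{pg}
Let $\bG$ be a commutative finite locally free group scheme over a scheme $X$. When $X$ has dimension one, three basic facts about $\rH^i(X,\bG)$ are classical: finiteness, duality and formulas for the Euler characteristic (see \cite{AM,MR,ADT}). Bragg and Olsson \cite{BO} extended the first of these to projective schemes of any dimension in characteristic $p$. They also defined flat cohomology with compact supports. At the end of their introduction they leave open duality, and independence of the compactification in general.

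This article treats these two questions and the Euler characteristic. In dimension greater than one the dual of $\bG$ is no longer a group scheme. On a smooth surface, for instance, the dual of $\boldsymbol\alpha_p$ is the Cartier operator on $2$-forms. We show that the right home for both $\bG$ and its dual is a category introduced by Kato \cite{Ka1,Ka2}.
\end{pg}

\begin{pg}{\bf Statements of results.}
Let $k$ be a perfect field of characteristic $p$, let $X$ be a separated $k$-scheme of finite type, and put $\Lambda=\bZ/p^N$. Let $X_\rp$ be the site of flat relatively perfect $X$-schemes with the \'etale topology. Write
\[
\bG^\rp\colon Y\longmapsto \R\Gamma_{\mathrm{fppf}}(Y,\bG)
\]
for the complex on $X_\rp$ given by flat cohomology. Let $\ms C(X)$ be the thick subcategory of $\mathrm D(X_\rp,\Lambda)$ generated by the coherent sheaves on $X$. Let $K_X$ be Kato's dualizing complex, and put $\bD_X=\R\cHom_\Lambda(-,K_X)$. These objects are recalled in \S\ref{S:rp}.
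\end{pg}

\begin{thm}[Duality]\label{T:dual}
Let $\bG$ be a finite flat group on $X$ killed by $p^{N-1}$.
\begin{enumerate}
\item The complex $\bG^\rp$ lies in $\ms C(X)$. In particular $\bG^\rp\simeq\bD_X\bD_X\bG^\rp$.
\item For every proper morphism $f\colon X\to S$ of separated $k$-schemes of finite type, $(\R f_*\bG)^\rp$ lies in $\ms C(S)$, and
\[
\R f_*\bD_X(\bG^\rp)\simeq \bD_S\bigl((\R f_*\bG)^\rp\bigr).
\]
\item If $k$ is finite and $X$ is proper, there is a perfect pairing of finite groups
\[
\rH^i(X,\bG)\times\Ext^{1-i}_\Lambda(\bG^\rp,K_X)\to\Lambda .
\]
\end{enumerate}
\end{thm}

Suppose now that $k$ is finite and that $X$ is open in a proper $k$-scheme $\oX$ on which $\bG$ is defined. Let $Z$ be a closed subscheme with complement $X$ and ideal $I$, and put $Z_n=V(I^n)$. Following \cite[\S10]{BO}, set
\[
\rH^i_c(X,\bG)=\varprojlim_n\rH^i\Bigl(\fib\bigl(\R\Gamma(\oX,\bG)\to\R\Gamma(Z_n,\bG)\bigr)\Bigr).
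\]

\begin{thm}[Duality with compact supports]\label{T:compact}
If $p^{N-1}\bG=0$, then $\rH^i_c(X,\bG)$ is profinite, and its Pontryagin dual is the discrete group $\Ext^{1-i}_\Lambda(\bG|_X^\rp,K_X)$. Consequently $\rH^i_c(X,\bG)$ depends only on $X$ and $\bG|_X$, and not on $\oX$ or on the extension of $\bG|_X$ to $\oX$.
\end{thm}

For a complex $C$ of abelian groups with finite total cohomology, put $\chi(C)=\prod_i|\rH^i(C)|^{(-1)^i}$. Write $\chi(X,M)$ for $\chi(\R\Gamma(X,M))$. Let $\fg$ be the Lie complex of $\bG$, a perfect complex on $X$ in degrees $0$ and $1$ (see \ref{P:beg}).

\begin{thm}[Euler--Poincar\'e formula]\label{T:euler}
Let $\bG$ be a finite flat group on a scheme $X$.
\begin{enumerate}
\item If $X$ is proper over $\bZ_p$, for example proper over a finite field, then $\R\Gamma(X,\bG)$ has finite total cohomology, and
\[
\chi(X,\bG)=\chi(X,\fg).
\]
\item If $X$ is proper over $\bZ$, then every $\rH^i(X,\bG)$ is finite. If moreover $\bG$ has odd order, these groups vanish for large $i$, and
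\[
\chi(X,\bG)=\chi(X,\fg)\cdot\prod_i\bigl|\rH^i(X(\mathbf C),\bG)^+\bigr|^{(-1)^i},
\]
where $+$ denotes the invariants under complex conjugation.
\end{enumerate}
\end{thm}

In these theorems $X$ need not be reduced, projective, or a local complete intersection. In \ref{T:euler} it need not be flat over the base.

\begin{rem}[Scope]
The deepest questions behind \cite{BO} are Artin's conjectures on supersingular surfaces \cite{Ar}: that $\rho=b_2$, and that supersingular K3 surfaces are unirational. For the second, Zou \cite{Zo} has left open only Artin invariant ten. This article falls short of those problems and proves nothing about them. It is a complement to \cite{BO} and \cite{Ka2}, on which it depends. The duality is in characteristic $p$ only, and over a perfect field it sees the cohomology group schemes only up to perfection.
\end{rem}

\begin{pg}{\bf Methods of proof.}
A family of finite flat groups need not have a filtration with simple quotients. We use a global substitute. Frobenius factors as a closed immersion followed by a flat surjection, with cokernel and kernel of height at most one. Dually, Verschiebung factors through groups of coheight at most one. So $p$ becomes invertible on $\bG$ modulo these two kinds of group, which forces $\bG$ into the thick subcategory they generate.

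Groups of coheight one have resolutions by vector groups. Groups of height one are described in \cite{BO} by the cotangent complex. On a singular scheme that complex can be unbounded, but its tail cancels in the description.

A thick subcategory does not control Euler characteristics. For \ref{T:euler} we therefore use \ref{T:compact} to pass to a blowup on which a filtration exists. In mixed characteristic we show in addition that the cohomology of $\bG$ becomes coherent at a sufficiently deep congruence level.
\end{pg}

\begin{pg}{\bf Relation with prior work.}
Duality for smooth curves is due to Artin and Milne \cite{AM}; see \cite{DH} for compact supports. Milne \cite{Mi} treated $\boldsymbol\mu_{p^n}$ on smooth surfaces. Kato \cite{Ka1,Ka2} proved duality for complexes generated by coherent sheaves. The new point in \ref{T:dual} is part (1), from which the rest follows by his theorem.

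For smooth proper $X$ there is another route to duality. Madapusi and Mondal \cite{MM} identify flat cohomology with the syntomic cohomology of an $F$-gauge, and one can then use duality for $F$-gauges; see also \cite{Ki}. Invariance under blowups, in the spirit of \cite{KST}, is already central to \cite[\S\S8--9]{BO}. Frobenius kernels in the B\'egueri resolution are used for groups of height one in \cite[2.11]{BO2}. For rings of integers, \ref{T:euler} amounts to the formulas of Mazur--Roberts \cite{MR} and Tate (see \cite{ADT}), and we use Tate's formulas in \S\ref{S:mixed}.
\end{pg}

\begin{pg}{\bf Organization of the article.}
Section \ref{S:dev} contains the d\'evissage. Theorem \ref{T:dual} is proved in \S\ref{S:rp} and \ref{T:compact} in \S\ref{S:compact}. Theorem \ref{T:euler} is proved in \S\S\ref{S:finite}--\ref{S:mixed}. Section \ref{S:ex} gives examples.
\end{pg}

\begin{pg}{\bf Conventions.}
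A \emph{finite flat group} is a commutative finite locally free group scheme. In characteristic $p$ it has \emph{height $\le1$} if its Frobenius is zero, and \emph{coheight $\le1$} if its Verschiebung is zero. In either case it is killed by $p$. Cohomology of group schemes is fppf cohomology. Fibres and cones are formed in derived $\infty$-categories. A triangulated subcategory is \emph{thick} if it is closed under retracts.
\end{pg}

\section{D\'evissage of finite flat groups}\label{S:dev}

\begin{pg}{\bf The B\'egueri resolution.}\label{P:beg}
A finite flat group $\bG$ on a scheme $X$ sits in an exact sequence
\[
0\to\bG\to\bB^0\to\bB^1\to0
\]
with $\bB^0$ and $\bB^1$ smooth, affine and commutative \cite[2.2.1]{Be}. Smooth groups have the same flat and \'etale cohomology. Hence the flat cohomology of $\bG$ is the \'etale cohomology of $[\bB^0\to\bB^1]$.

The \emph{Lie complex} is $\fg=[\Lie\bB^0\to\Lie\bB^1]$. It is dual to the co-Lie complex \cite[VII, 3.1]{Il}. So it does not depend on the resolution, commutes with base change, and takes short exact sequences to triangles. If an integer $m$ kills $\bG$, then multiplication by $m$ on $\bB^0$ factors through $\bB^1$. This gives a null-homotopy of $m$ on $[\bB^0\to\bB^1]$ and on $\fg$.

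Let $X_0\subset X$ be defined by an ideal $J$ of square zero. By smoothness of the $\bB^i$ there is a triangle
\begin{equation}\label{E:sq}
\R\Gamma(X,\fg\otimes^\rL J)\to\R\Gamma(X,\bG)\to\R\Gamma(X_0,\bG),
\end{equation}
functorial in the pair $(X,X_0)$.
\end{pg}

\begin{lem}\label{L:factor}
Let $\bG$ be a finite flat group on an $\bF_p$-scheme. There are exact sequences of finite flat groups
\[
0\to\bG\to\bP\to\bH_1\to0,\qquad 0\to\bH_0\to\bP\to\bG^{(p)}\to0,
\]
such that $\bH_0$ and $\bH_1$ have height $\le1$ and the composite $\bG\to\bP\to\bG^{(p)}$ is Frobenius.
\end{lem}

\begin{proof}
The relative Frobenius of $\bB^i$ is finite, locally free and surjective. Let $\bH_i$ be its kernel. Let $\bP\subset\bB^0$ be the preimage of $\bG^{(p)}\subset\bB^{0,(p)}$ under Frobenius. This gives the second sequence. The group $\bP$ is the kernel of $\bB^0\to\bB^{1,(p)}$, so it is also the preimage of $\bH_1\subset\bB^1$. This gives the first sequence.
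\end{proof}

\begin{prop}\label{P:thick}
Let $\bG$ be a finite flat group killed by $p^{N-1}$ on an $\bF_p$-scheme $X$. Then $\bG$ lies in the thick subcategory of $\mathrm D(X_{\mathrm{fppf}},\Lambda)$ generated by the finite flat groups of height $\le1$ and those of coheight $\le1$.
\end{prop}

\begin{proof}
All the groups in \ref{L:factor} are killed by $p^N$. Hence Frobenius $\bG\to\bG^{(p)}$ becomes invertible in the Verdier quotient by the given subcategory. Apply \ref{L:factor} to the Cartier dual of $\bG$ and dualize both sequences. This shows that Verschiebung $\bG^{(p)}\to\bG$ becomes invertible as well.

Thus the endomorphism $p$ of $\bG$ is both invertible and nilpotent in the quotient, and $\bG$ is zero there. The kernel of the quotient functor is the thick subcategory itself.
\end{proof}

\section{Flat cohomology on the relatively perfect site}\label{S:rp}

\begin{pg}{\bf Kato's duality.}
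In this section all varieties are separated schemes of finite type over a perfect field $k$ of characteristic $p$. An $X$-scheme $Y$ is \emph{relatively perfect} if the relative Frobenius $Y\to Y\times_{X,\F}X$ is an isomorphism. The site $X_\rp$ consists of the flat ones, with the \'etale topology. For $X=\Spec k$ it is the site of perfect $k$-schemes.

A coherent sheaf $\ms F$ on $X$ defines by pullback a sheaf on $X_\rp$, again written $\ms F$. This operation is exact. A bounded below complex $M$ of fppf sheaves defines a complex $M^\rp\colon Y\mapsto\R\Gamma_{\mathrm{fppf}}(Y,M)$. Flat relatively perfect schemes are stable under base change, so $\R f_*(M^\rp)=(\R f_*M)^\rp$. By \ref{P:beg}, the complex $\bG^\rp$ has cohomology in degrees $0$ and $1$ only.

Let $\omega_X^\bullet$ be the coherent dualizing complex of $X$ over $k$. We use the following theorem, proved in \cite{Ka1} for smooth varieties and in \cite{Ka2} in general.
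\end{pg}

\begin{thm}[Kato]\label{T:kato}
There are bounded complexes $K_X\in\mathrm D(X_\rp,\Lambda)$, compatible with open immersions, with the following properties.
\begin{enumerate}
\item[(a)] The functor $\bD_X$ preserves $\ms C(X)$, and $\mathrm{id}\to\bD_X\bD_X$ is an isomorphism on $\ms C(X)$.
\item[(b)] For $f\colon X\to S$ proper, $\R f_*$ maps $\ms C(X)$ to $\ms C(S)$, and $\R f_*\bD_X\simeq\bD_S\R f_*$ on $\ms C(X)$.
\item[(c)] For coherent $\ms F$ there is a functorial isomorphism
\[
\bD_X\ms F\simeq\R\cHom_{\ms O_X}(\ms F,\omega_X^\bullet)[-1].
\]
\item[(d)] If $X$ is smooth of pure dimension $d$, then $K_X=W_N\Omega^d_{X,\log}[d]$. For $X=\Spec k$ we have $K_X=\Lambda$, and {\rm(c)} is given by the Artin--Schreier extension.
\end{enumerate}
\end{thm}

Kato works with the triangulated subcategory generated by the coherent sheaves. The assertions pass to retracts.

\begin{cor}\label{C:finite}
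Let $k$ be finite, $X$ proper and $M\in\ms C(X)$. Then $\R\Gamma(X,M)$ has finite total cohomology, and
\[
\rH^i(X,M)\times\rH^{1-i}(X,\bD_XM)\to\rH^1(k,\Lambda)=\Lambda
\]
is a perfect pairing.
\end{cor}

\begin{proof}
By \ref{T:kato}(b) we may assume that $X=\Spec k$. The objects for which the assertion holds form a thick subcategory, so we may assume that $M=\ms O$. By (d) the pairing is then the trace form $k\times k\to\bF_p\subset\Lambda$.
\end{proof}

\begin{pg}{\bf Groups of height one.}\label{P:hoobler}
Let $\bH$ be a finite flat group of height $\le1$, with Lie algebra $\ms L$. The derived Hoobler sequence \cite[1.19]{BO} is a triangle
\begin{equation}\label{E:hoobler}
\R\Gamma(R,\bH)[1]\to\ms L\otimes\F_*\rL\mathrm Z\Omega^1_R\xrightarrow{\ \mathrm C-\widetilde\rho\ }\ms L\otimes\rL\Omega^1_R,
\end{equation}
functorial in $\Spec R\to X$. Here $\rL\Omega^1$ is the cotangent complex, and $\rL\mathrm Z\Omega^1$ is the left Kan extension of closed $1$-forms from polynomial rings. The map $\mathrm C$ is the Cartier operator, and $\widetilde\rho$ is a $p$-linear map.

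The triangle is constructed in \cite[\S3]{BO} by Kan extension and sheafification from a sequence of sheaves killed by $p$. It is therefore $\bF_p$-linear.

For a polynomial ring $P$ the sequence
\[
0\to P\to\F_*P\to\F_*\mathrm Z\Omega^1_P\xrightarrow{\mathrm C}\Omega^1_P\to0
\]
is exact and $P$-linear. It gives, for every $R$, an $R$-linear triangle
\begin{equation}\label{E:cartier}
\cone(R\to\F_*R)\to\F_*\rL\mathrm Z\Omega^1_R\xrightarrow{\ \mathrm C\ }\rL\Omega^1_R .
\end{equation}
Put
\[
\ms A_X=\ms L\otimes\F_*\rL\mathrm Z\Omega^1_X,\qquad \ms B_X=\ms L\otimes\rL\Omega^1_X .
\]
By \eqref{E:cartier}, these are complexes in degrees $\le0$ with coherent cohomology sheaves.
\end{pg}

\begin{lem}\label{L:trunc}
Let $\varphi\colon A\to B$ be a map of complexes of sheaves whose fibre has cohomology in degrees $\ge-1$. Then $\fib(\varphi)\simeq\fib(\tau^{\ge-2}\varphi)$.
\end{lem}

\begin{proof}
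The long exact sequence shows that $\ms H^i(\varphi)$ is an isomorphism for $i\le-3$. So $\tau^{\le-3}\varphi$ is an isomorphism.
\end{proof}

\begin{prop}\label{P:height}
In $\mathrm D(X_\rp,\bF_p)$ there is a map $\ms A_X\to\ms B_X$ with
\[
\bH^\rp[1]\simeq\fib(\ms A_X\to\ms B_X)\simeq\fib(\tau^{\ge-2}\ms A_X\to\tau^{\ge-2}\ms B_X).
\]
In particular $\bH^\rp\in\ms C(X)$.
\end{prop}

\begin{proof}
Let $\Spec A\subset X$ be open, and let $R$ be a flat relatively perfect $A$-algebra. Then $R\otimes^\rL_A\F_*A\simeq\F_*R$. The relative Frobenius is thus an isomorphism also in the derived sense. It induces the zero map on cotangent complexes, so $\rL\Omega^1_{R/A}=0$ and $R\otimes_A\rL\Omega^1_A\simeq\rL\Omega^1_R$. By \eqref{E:cartier}, the formation of $\F_*\rL\mathrm Z\Omega^1$ also commutes with the base change $A\to R$.

Hence the last two terms of \eqref{E:hoobler}, as complexes on $X_\rp$, are the pullbacks of $\ms A_X$ and $\ms B_X$. This gives the first isomorphism, and \ref{L:trunc} gives the second. By flatness, truncation commutes with pullback. So the truncated complexes are bounded and have coherent cohomology sheaves.
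\end{proof}

\begin{proof}[Proof of \ref{T:dual}]
A group $\bH$ of coheight $\le1$ has the Artin--Milne resolution
\begin{equation}\label{E:AM}
0\to\bH\to\mathbf V\to\mathbf V^{(p)}\to0
\end{equation}
by vector groups (\cite{AM}; see also \cite[\S2]{BO}). So $\bH^\rp\in\ms C(X)$. By \ref{P:height} the same holds in height $\le1$. The functor $M\mapsto M^\rp$ is exact, so \ref{P:thick} gives $\bG^\rp\in\ms C(X)$. The remaining assertions follow from \ref{T:kato} and \ref{C:finite}.
\end{proof}

\section{Compactly supported cohomology}\label{S:compact}

\begin{pg}
Keep the notation of \ref{T:compact}. Write $j\colon X\to\oX$ and $i_n\colon Z_n\to\oX$ for the inclusions, and $\bD=\bD_{\oX}$. Let $\R\underline\Gamma_Z$ be the fibre of $\mathrm{id}\to\R j_*j^*$ on $\oX_\rp$. By flat base change it agrees with the usual local cohomology on coherent sheaves. For a bounded complex $M$ of fppf sheaves of $\Lambda$-modules on $\oX$, put
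\[
M_n=\fib\bigl(M^\rp\to\R i_{n*}(M|_{Z_n})^\rp\bigr).
\]
By \ref{T:dual} we have $\bG_n\in\ms C(\oX)$. Moreover $j^*\bG_n=\bG|_X^\rp$, and $\rH^i_c(X,\bG)=\varprojlim\rH^i(\oX,\bG_n)$.

Call a tower $(C_n)$ of complexes on $\oX_\rp$ \emph{admissible} if it is uniformly bounded above and
\[
\varinjlim_n\ms H^i(\R\underline\Gamma_Z\bD C_n)=0\qquad\text{for all }i.
\]
Admissibility is preserved by shifts, cones and retracts. For towers of sheaves it is preserved by pro-isomorphisms.
\end{pg}

\begin{lem}\label{L:deligne}
For a coherent sheaf $\ms F$ on $\oX$, the tower $(I^n\ms F)$ is admissible.
\end{lem}

\begin{proof}
Deligne's formula \cite[Appendix]{RD} says that
\[
\varinjlim\R\cHom(I^n\ms F,\omega^\bullet)=\R j_*j^*\R\cHom(\ms F,\omega^\bullet).
\]
This complex has no local cohomology along $Z$. Now apply \ref{T:kato}(c).
\end{proof}

\begin{prop}\label{P:adm}
The tower $(\bG_n)$ is admissible.
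\end{prop}

\begin{proof}
The complexes $M$ for which $(M_n)$ is admissible form a thick subcategory. By \ref{P:thick} it suffices to treat a group $\bH$ of height or coheight $\le1$. In coheight $\le1$, the resolution \eqref{E:AM} gives $\bH_n=[I^n\ms V\to I^n\F^*\ms V]$ for a locally free sheaf $\ms V$, and \ref{L:deligne} applies.

Suppose that $\bH$ has height $\le1$. Put $\ms A_n=\fib(\ms A_{\oX}\to i_{n*}\ms A_{Z_n})$, and define $\ms B_n$ in the same way. By functoriality of \eqref{E:hoobler} and by \ref{L:trunc},
\[
\bH_n[1]\simeq\fib(\tau^{\ge-2}\ms A_n\to\tau^{\ge-2}\ms B_n).
\]
The truncated complexes lie in degrees $[-2,1]$. In view of \ref{L:deligne}, it is enough to show that $(\ms H^i\ms A_n)$ is pro-isomorphic to $(I^n\ms H^i\ms A_{\oX})$ for every $i$, and likewise for $\ms B$.

We claim that
\[
\ms A_{\oX}\otimes^\rL\ms O/I^n\to i_{n*}\ms A_{Z_n}
\]
is a pro-isomorphism on each cohomology sheaf, and likewise for $\ms B$. By \eqref{E:cartier} it suffices to check the corresponding claim for $\ms O$, $\F_*\ms O$ and $\rL\Omega^1$.

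For $\ms O$ there is nothing to prove. For $\F_*\ms O$, the Frobenius powers of the ideals $I^n$ are cofinal with the $I^n$, and the higher Tor sheaves are pro-zero by Artin--Rees. For $\rL\Omega^1$ the cone is $\rL\Omega^1_{Z_n/\oX}$. Its cohomology sheaves are pro-zero because $\oX$ is noetherian \cite[X.12]{An}. This proves the claim.

By Artin--Rees again, the tower $\ms H^i(\ms A_{\oX}\otimes^\rL\ms O/I^n)$ is pro-isomorphic to $\ms H^i(\ms A_{\oX})/I^n$. The long exact sequence defining $\ms A_n$ now gives the required description of $\ms H^i\ms A_n$. The same argument applies to $\ms B$.
\end{proof}

\begin{proof}[Proof of \ref{T:compact}]
By \ref{C:finite}, the group $\rH^i(\oX,\bG_n)$ is finite, with dual $\rH^{1-i}(\oX,\bD\bG_n)$. Hence $\rH^i_c(X,\bG)$ is profinite, with Pontryagin dual $\varinjlim\rH^{1-i}(\oX,\bD\bG_n)$.

The complexes $\bD\bG_n$ are uniformly bounded below, and \'etale cohomology on $\oX$ commutes with filtered colimits. So \ref{P:adm} shows that restriction to $X$ identifies this colimit with
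\[
\rH^{1-i}(X,\bD_X\bG|_X^\rp)=\Ext^{1-i}_\Lambda(\bG|_X^\rp,K_X).\qedhere
\]
\end{proof}

We also need the independence of the compactification for the pullback map itself.

\begin{cor}\label{C:cdh}
Let $\pi\colon\oX'\to\oX$ be proper and an isomorphism over $X$. Define $\bG'_n$ on $\oX'$ using the ideal $I\ms O_{\oX'}$. Then the cones of the maps
\[
\R\Gamma(\oX,\bG_n)\to\R\Gamma(\oX',\bG'_n)
\]
have pro-zero cohomology groups.
\end{cor}

\begin{proof}
By \ref{T:kato}(b),
\[
\R\underline\Gamma_Z\bD\R\pi_*\bG'_n\simeq\R\pi_*\R\underline\Gamma_{\pi^{-1}Z}\bD_{\oX'}\bG'_n.
\]
So $(\R\pi_*\bG'_n)$ is admissible by \ref{P:adm}, and hence so is $C_n=\cone(\bG_n\to\R\pi_*\bG'_n)$.

Since $j^*C_n=0$, we have $\R\underline\Gamma_Z\bD C_n=\bD C_n$. Therefore $\varinjlim\rH^i(\oX,\bD C_n)=0$ for all $i$. These groups are finite, so the system is ind-zero. By \ref{C:finite}, the dual system $\rH^{1-i}(\oX,C_n)$ is pro-zero.
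\end{proof}

\section{Euler characteristics over finite fields}\label{S:finite}

\begin{pg}
In this section $X$ is proper over $\bF_p$. We prove that
\[
\delta(X,\bG):=\chi(X,\bG)/\chi(X,\fg)
\]
equals $1$. This number is multiplicative in short exact sequences.

If $\bG$ has order prime to $p$, then $\fg=0$. Also $\chi(X,\bG)=1$, because the groups $\rH^i(X_{\overline{\bF}_p},\bG)$ are finite, and every finite $\widehat\bZ$-module has Euler characteristic $1$. So we assume that $\bG$ has $p$-power order. Then $\delta(X,\bG)$ is defined by \ref{T:dual} and \ref{C:finite}. By \eqref{E:sq} it does not change under nilpotent thickenings of $X$.
\end{pg}

\begin{lem}\label{L:deltaone}
If $\bH$ has height or coheight $\le1$, then $\delta(X,\bH)=1$.
\end{lem}

\begin{proof}
In coheight $\le1$, use \eqref{E:AM} to compute both the cohomology and the Lie complex. Both Euler characteristics equal $\chi(X,\ms V)/\chi(X,\F^*\ms V)$.

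In height $\le1$, Proposition \ref{P:height} gives
\[
\chi(X,\bH)=\chi(X,\tau^{\ge-2}\ms B_X)/\chi(X,\tau^{\ge-2}\ms A_X).
\]
We compute this ratio with a different map, namely $\mathrm C\colon\ms A_X\to\ms B_X$. By \eqref{E:cartier} its fibre is $\cone(\ms L\to\F_*\F^*\ms L)$, which lies in degrees $\ge-1$. So \ref{L:trunc} applies, and the ratio is $\chi(X,\ms L)/\chi(X,\F^*\ms L)$.

On the other hand, $\bH$ is locally $\Spec\ms O[x_1,\dots,x_r]/(x_1^p,\dots,x_r^p)$, with the $x_a$ generating the augmentation ideal. Its co-Lie complex therefore has $\ms H^0=\ms L^\vee$ and $\ms H^{-1}=\F^*\ms L^\vee$, the latter spanned by the classes of the $x_a^p$. So the Lie complex has cohomology sheaves $\ms L$ and $\F^*\ms L$, and gives the same ratio.
\end{proof}

\begin{lem}\label{L:blowup}
Let $\pi\colon X'\to X$ be the blowup of a closed subscheme $Z=V(I)$, and put $Z'=\pi^{-1}Z$. Then
\[
\delta(X,\bG)\,\delta(Z',\bG)=\delta(X',\bG)\,\delta(Z,\bG).
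\]
\end{lem}

\begin{proof}
For large $n$ the map $I^n\to\R\pi_*(I^n\ms O_{X'})$ is an isomorphism, by Serre's theorems for the Rees algebra. By the projection formula, for such $n$,
\[
\chi(X,\fg)\,\chi(Z'_n,\fg)=\chi(X',\fg)\,\chi(Z_n,\fg).
\]

Let $T_n$ be the cones in \ref{C:cdh}, for the morphism $\pi$. By \eqref{E:sq}, the fibre of $T_{n+1}\to T_n$ is a shift of
\[
\R\Gamma\Bigl(X,\fg\otimes^\rL\cone\bigl(I^n/I^{n+1}\to\R\pi_*(I^n\ms O_{X'}/I^{n+1}\ms O_{X'})\bigr)\Bigr).
\]
This vanishes for large $n$. So the tower $(T_n)$ is eventually constant. It has pro-zero cohomology by \ref{C:cdh}, hence $T_n=0$ for large $n$. This gives the first displayed identity with $\bG$ in place of $\fg$. Divide the two identities, and use the invariance of $\delta$ under thickenings.
\end{proof}

\begin{prop}\label{P:eulerp}
We have $\delta(X,\bG)=1$.
\end{prop}

\begin{proof}
We use induction on $\dim X$, and may assume that $X$ is reduced and nonempty. There are a dense open $U\subset X$ and an integer $s$ such that, over $U$, the kernels $\bG[\F^a]$ with $a\le s$ are flat and $\bG/\bG[\F^s]$ is \'etale. Filter this \'etale group by the images of the powers of $p$. An \'etale group killed by $p$ has coheight $\le1$. We obtain a filtration of $\bG|_U$ by finite flat subgroups whose quotients have height or coheight $\le1$.

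By \cite[I, 5.2.2]{RG} there is a blowup $X'\to X$, with centre $Z$ supported on $X\setminus U$, on which the closures of these subgroups are flat. The open $U$ is schematically dense in $X'$. Hence the closures form a filtration of $\bG_{X'}$ by subgroups, and the vanishing of Frobenius or Verschiebung on a quotient extends from $U$ to $X'$. By \ref{L:deltaone} we get $\delta(X',\bG)=1$.

The schemes $Z$ and $Z'$ have smaller dimension than $X$. The result follows from \ref{L:blowup} and the induction hypothesis.
\end{proof}

\section{Euler characteristics in mixed characteristic}\label{S:mixed}

\begin{pg}
Let $X$ be proper over $\bZ$ or $\bZ_p$, and let $\bG$ be killed by $p^n$. Put $X_r=V(p^r)$, and let $i\colon X_1\to X$ be the inclusion. Let $\ms G$ be the complex $[\bB^0\to\bB^1]$ on the small \'etale site of $X$, which computes the flat cohomology of $\bG$.

Fix $m\ge\max(n,2)$ such that $p^m\ms O_X$ has no $p$-torsion. For a smooth affine commutative group $\bB$ on $X$, let $\bB(p^r)$ be the restriction along $i$ of the kernel of $\bB\to\bB|_{X_r}$. It is an \'etale sheaf on $X_1$.
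\end{pg}

\begin{lem}\label{L:p}
For $r\ge m$, multiplication by $p$ is an isomorphism $\bB(p^r)\to\bB(p^{r+1})$.
\end{lem}

\begin{proof}
Let $A$ be the strict henselization of $X$ at a point of $X_1$. \'Etale coordinates $x=(x_1,\dots,x_d)$ at the identity identify the stalk of $\bB(p^r)$ with $(p^rA)^d$. On an \'etale neighbourhood of the origin, multiplication by $p$ is $x\mapsto px+h(x)$, with the components of $h$ in $(x)^2$.

Substitute $x=p^ry$. The map becomes $p^{r+1}(y+p^{r-1}\tilde h(y))$ for suitable functions $\tilde h$. The map $y\mapsto y+p^{r-1}\tilde h(y)$ is the identity modulo $p$. By Hensel's lemma it takes every value in $A^d$, which proves surjectivity.

For injectivity, suppose that $px+h(x)=0$, and let $\mathfrak a\subset p^rA$ be the ideal generated by the $x_a$. Then
\[
p\mathfrak a\subset\mathfrak a^2\subset p^r\mathfrak a\subset p\cdot p\mathfrak a .
\]
So $p\mathfrak a=0$ by Nakayama's lemma. Since $p^rA$ has no $p$-torsion, $\mathfrak a=0$.
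\end{proof}

\begin{prop}\label{P:deep}
There is an isomorphism
\[
[\bB^0(p^m)\to\bB^1(p^m)]\simeq i^*(\fg\otimes^\rL p^m\ms O_X).
\]
Consequently $\R\Gamma(X_1,i^*\ms G)$ has finite total cohomology, and $\chi(X_1,i^*\ms G)=\chi(X,\fg)$.
\end{prop}

\begin{proof}
By \ref{P:beg}, multiplication by $p^n$ is null-homotopic on both complexes. Their terms have no $p$-torsion, by \ref{L:p} and the choice of $m$. So for both complexes $\ms H^0=0$, and $\ms H^1$ can be computed after reducing the terms modulo $p^n$.

By \ref{L:p}, and because $(p^m)^2\subset(p^{m+n})$, we have
\[
\bB^a(p^m)/p^n=\bB^a(p^m)/\bB^a(p^{m+n})=i^*\bigl(\Lie\bB^a\otimes p^m\ms O_X/p^{m+n}\ms O_X\bigr),
\]
compatibly with the differentials. Thus the two sheaves $\ms H^1$ agree, which proves the first assertion.

The cohomology sheaves of $\fg\otimes^\rL p^m\ms O_X$ are coherent and supported on $X_1$. We therefore obtain a triangle
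\[
\R\Gamma(X,\fg\otimes^\rL p^m\ms O_X)\to\R\Gamma(X_1,i^*\ms G)\to\R\Gamma(X_m,\bG).
\]
By \ref{P:eulerp} and \eqref{E:sq}, the last term has finite total cohomology and Euler characteristic $\chi(X_m,\fg)$. Finally,
\[
\chi(X,\fg\otimes^\rL p^m\ms O_X)\,\chi(X_m,\fg)=\chi(X,\fg).\qedhere
\]
\end{proof}

\begin{proof}[Proof of \ref{T:euler}]
Both sides are multiplicative over the primary components of $\bG$.

(1) The complex $\ms G$ has torsion cohomology sheaves. So proper base change gives $\R\Gamma(X,\bG)=\R\Gamma(X_1,i^*\ms G)$. For the $p$-primary component, apply \ref{P:deep}. The other components are \'etale and have zero Lie complex. Their Euler characteristic is $1$, by the first paragraph of \S\ref{S:finite}.

(2) Suppose that $\bG$ has $p$-power order. It is \'etale over $X[1/p]$. Let $f\colon X\to\Spec\bZ$ be the structure map, and let $u$ denote the open immersions obtained by inverting $p$. Proper base change gives a triangle
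\[
\R\Gamma(\Spec\bZ,u_!\R f_*\bG|_{X[1/p]})\to\R\Gamma(X,\bG)\to\R\Gamma(X_1,i^*\ms G).
\]
The last term is covered by \ref{P:deep}. The complex $\R f_*\bG|_{X[1/p]}$ is bounded and constructible. So the first term has finite cohomology groups, which vanish in large degrees if $p$ is odd \cite[II, \S\S2--3]{ADT}.

It remains to show that $\chi(\Spec\bZ,u_!\ms F)=|M^+|$ when $p$ is odd and $\ms F$ is a constructible $p$-primary sheaf on $\Spec\bZ[1/p]$ with geometric generic stalk $M$. Choose a finite set of primes $\Sigma\ni p$ outside which $\ms F$ is locally constant. Sheaves supported at closed points have Euler characteristic $1$. Hence
\[
\chi(\Spec\bZ,u_!\ms F)=\chi(\Spec\bZ[1/\Sigma],M)\Big/\prod_{\ell\in\Sigma}\chi(\mathbf Q_\ell,M).
\]
By Tate's global formula \cite[I, 5.1]{ADT}, the numerator is $|M^+|/|M|$. By his local formula \cite[I, 2.8]{ADT}, the factor at $p$ is $1/|M|$ and the other factors are $1$. The quotient is $|M^+|$.
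\end{proof}

\section{Examples}\label{S:ex}

\begin{example}[Smooth varieties]
Let $X$ be smooth of pure dimension $d$ over a finite field, and take $\bG=\bZ/p$. Theorem \ref{T:compact} pairs $\rH^i_c(X,\bZ/p)$ with $\rH^{d+1-i}(X,\Omega^d_{\log})$. For $d=1$ the latter group is $\rH^{3-i}(X,\boldsymbol\mu_p)$, as in \cite{AM,DH}.
\end{example}

\begin{example}[Isogenies]
Let $X$ be proper over a finite field, and let $\bG$ be the kernel of an isogeny $\mathbf A\to\mathbf A'$ of abelian schemes over $X$. Then $\fg=[\Lie\mathbf A\to\Lie\mathbf A']$, so
\[
\chi(X,\bG)=\chi(X,\Lie\mathbf A)/\chi(X,\Lie\mathbf A').
\]
In particular $\chi(X,\mathbf A[n])=1$ for every $n\ge1$.
\end{example}

\begin{example}[The integers]
Let $X=\Spec\bZ$ and let $p$ be odd. For $\bG=\bZ/p$, the Lie complex is zero and the archimedean factor is $p$. For $\bG=\boldsymbol\mu_p$, the Lie complex is $[\bZ\xrightarrow{p}\bZ]$ and the archimedean factor is $1$. Theorem \ref{T:euler} gives Euler characteristics $p$ and $1/p$. These are accounted for by $\rH^0(\bZ,\bZ/p)$ and $\rH^3(\bZ,\boldsymbol\mu_p)$.
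\end{example}

\end{document}
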